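\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\theenumi}{\roman{enumi}}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{hypothesis}[equation]{Hypothesis}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\newtheorem{conventions}[equation]{Conventions}
\newtheorem{notation}[equation]{Notation}

\begin{document}
\title{Boolean Affine Planes and Infinite Fano Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathcal A$ be an affine plane, finite or infinite, in which every
parallelogram has parallel diagonals. We prove that $\mathcal A$ is a
translation plane. Hence a projective plane in which every quadrangle has
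collinear diagonal points is a Moufang plane of characteristic~$2$.
We also deduce that the little Pappus condition and the Thomsen condition
together characterize translation planes in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
\noindent
A projective plane is called a {\it Fano plane} if the three diagonal points
of each of its quadrangles are collinear. This is the case left aside by
Moufang \cite{moufang} when she derived alternative coordinates from the
theorem of the complete quadrilateral. In 1956, Gleason \cite{gleason} proved
that every finite Fano plane is desarguesian. His method was carried further,
again for finite planes, by L\"uneburg and Kegel \cite{luneburg,kegel}.
It uses finiteness twice: elations are found in the center of a finite
$2$-group, and a counting argument shows that there are enough of them.

In this paper we remove the assumption of finiteness. Moreover, we impose the
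Fano condition only on those quadrangles that have two diagonal points on
{\it one} given line. Following \cite{banakh}, we call an affine plane
{\it Boolean} if the diagonals of each of its parallelograms are parallel.

\begin{theorem}\label{thm1}
An affine plane is Boolean if and only if it is a translation plane whose
translation group has exponent~$2$.
\end{theorem}

Letting the line at infinity vary, we obtain all Fano planes.

\begin{theorem}\label{thm2}
For a projective plane $\mathcal P$, the following are equivalent.
\begin{enumerate}
\item $\mathcal P$ is a Fano plane.
\item $\mathcal P$ is the Moufang plane over a field, a skew field or an
octonion division algebra of characteristic~$2$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm1} is also the main case of a result valid in all
characteristics. The two conditions in it are recalled in
Definition~\ref{defPT}.

\begin{theorem}\label{thm3}
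An affine plane is a translation plane if and only if it satisfies both the
little Pappus condition and the Thomsen condition.
\end{theorem}

\begin{definition}\label{defPT}
Consider points $p_0,\ldots,p_6$ of an affine plane and mutually parallel lines
$k_0,\ldots,k_6$ with $p_i\in k_i$. Suppose that $p_{i-1}$ and $p_i$ lie on a
line in the parallel class $C_i$, where none of $C_1,\ldots,C_6$ contains~$k_0$.
The {\it little Pappus condition} says that $p_6=p_0$ whenever
$k_{i+2}=k_i$ and $C_{i+3}=C_i$ for all~$i$.
The {\it Thomsen condition} says that $p_6=p_0$ whenever
$k_{i+3}=k_i$ and $C_{i+2}=C_i$ for all~$i$.
\end{definition}

Argunov and Gleason asked whether every infinite Fano plane is desarguesian.
Taken literally, this cannot be true, since there are octonion division algebras
over ${\mathbb F}_2(r,s,t)$; the conclusion to aim for is the Moufang property.
Khubezhty \cite{khub} has announced a complete description of the infinite Fano
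planes, which he presents as a positive solution of the Argunov--Gleason
problem. He also refers to earlier work by Rashevskii and Skornyakov.
We have seen only the abstract and the opening of \cite{khub} and have not
checked its argument. To the extent that it establishes Theorem~\ref{thm2},
the priority belongs there. Nothing below depends on it. That announcement
concerns planes in which the Fano condition holds for all quadrangles.
We know of no earlier proof or announcement of Theorem~\ref{thm1} or
Theorem~\ref{thm3} for infinite planes.

The implications among the affine closure conditions were studied by
Klingenberg \cite{klingenberg}; see also \cite{pickert}. We do not answer the
following old question, but Theorem~\ref{thm3} reduces it to deciding whether the
little Pappus condition implies the Thomsen condition.

\begin{question}
{\em Is every affine plane that satisfies the little Pappus condition a
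translation plane?}
\end{question}

\begin{conventions}
Permutations act on the right, $g^h=h^{-1}gh$ and $[g,h]=g^{-1}h^{-1}gh$.
A {\it direction} is a parallel class, regarded as a set of lines. The line in
the direction $A$ through the point $p$ is denoted by $A_p$.
A {\it translation} is a collineation that fixes every direction and is either
trivial or without fixed points. A {\it translation plane} is an affine plane
whose translation group is transitive on points; this group is then abelian and
regular \cite[Chapter~IV]{HP}.
\end{conventions}

\noindent
Section~\ref{sec2} contains the two facts about permutation groups that replace
finiteness. Section~\ref{sec3} introduces the groups to which we apply them in
Section~\ref{sec4}. The three theorems are deduced in Section~\ref{sec5}.

\smallskip
\section{Pairs of regular permutation groups}\label{sec2}

\noindent
The whole of this section takes place in the following setting.

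\begin{hypothesis}\label{hyp}
$\Omega$ is a set with at least two elements, and $G$ and $H$ are elementary
abelian $2$-groups of permutations of $\Omega$, both regular. For all
$g\in G$ and $h\in H$, the following hold.
\begin{enumerate}
\item $(gh)^4=1$.
\item If $\omega g=\omega h$ for some $\omega\in\Omega$, then $gh=hg$.
\end{enumerate}
\end{hypothesis}

The guiding example is a commutative ${\mathbb F}_2$-algebra $\Omega$ in which
all squares vanish, with $G$ consisting of the maps $x\mapsto x+r$ and $H$ of the
maps $x\mapsto x+r+xr$; see \cite{caranti} for this correspondence between
regular groups and radical rings. In this example $\langle G,H\rangle$ can have
trivial center. The subgroups $h^\perp$ defined next play the role of
annihilators, and Corollary~\ref{nakayama} is modeled on Nakayama's lemma.

\begin{notation}\label{disp}
For a permutation $s$ of $\Omega$ and $\omega\in\Omega$, let $\delta_s(\omega)$ be
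the element of $H$ that maps $\omega$ to $\omega s$. We call the values of
$\delta_s$ the {\it displacements} of~$s$. For $h\in H$, let $\varphi_h(\omega)$ be
the element of $G$ that maps $\omega$ to $\omega h$, and put
$$h^\perp=\{e\in H;\ \varphi_h(\omega e)=\varphi_h(\omega)
\text{ for all }\omega\in\Omega\}.$$
This is a subgroup of $H$.
\end{notation}

\begin{lemma}\label{basic}
Let $g\in G$, let $e,f,h\in H$ and let $s$ be a permutation of $\Omega$.
\begin{enumerate}
\item $e\in h^\perp$ if and only if $h\in e^\perp$. In particular,
$f^\perp\cap(hf)^\perp\subseteq h^\perp$.
\item $\delta_{s^f}(\omega)=\delta_s(\omega f)$ for all $\omega\in\Omega$.
\item The displacements of $[g,h]$ are the products
$\delta_g(\omega)\delta_g(\omega h)$ for $\omega\in\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $\varphi_h(\omega)\varphi_e(\omega h)$ and $\varphi_e(\omega)\varphi_h(\omega e)$
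map $\omega$ to $\omega he$, so they are equal. This gives the first claim in (i).
The second follows because $e^\perp$ is a subgroup.
We have $\omega fsf=\omega f\delta_s(\omega f)f=\omega\delta_s(\omega f)$, which is (ii).
Finally, $[g,h]=ghgh$ maps $\omega hg=\omega h\,\delta_g(\omega h)$ to
$\omega gh=\omega h\,\delta_g(\omega)$, which gives (iii).
\end{proof}

\begin{lemma}\label{square}
Let $g\in G$ and $h\in H$. Then every displacement of $[g,h]$ lies in $h^\perp$.
\end{lemma}

\begin{proof}
For $y\in G$ and $f\in H$ we have $[y,y^f]=(yf)^4=1$. Hence the $H$-conjugates of
$y$ generate an abelian group $M_y$, which is normalized by $H$.
Put $w=[g,h]=gg^h$. Then $w\in M_g$, and $w$ commutes with $h$.

Let $e$ be a displacement of $w$, let $\omega\in\Omega$ be arbitrary and put
$x=\varphi_h(\omega)$. By Lemma~\ref{basic}(ii), there is $f\in H$ such that
$\omega w^f=\omega e$. By Hypothesis~\ref{hyp}(ii), $x$ commutes with $h$. It also
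commutes with $g$, so $w=[gx,h]\in M_{gx}$. Therefore $w^f$ lies in
$M_g\cap M_{gx}$. It thus commutes with $g$ and with $gx$, and hence with~$x$.
Since $w^f$ commutes with $h$ as well,
$$\omega eh=\omega w^fh=\omega hw^f=\omega xw^f=\omega w^fx=\omega ex.$$
This says that $\varphi_h(\omega e)=\varphi_h(\omega)$.
\end{proof}

\begin{proposition}\label{tfae}
For $g\in G$ and $h\in H$, the following are equivalent.
\begin{enumerate}
\item $gh=hg$.
\item Some displacement of $g$ lies in $h^\perp$.
\item Every displacement of $g$ lies in $h^\perp$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\omega gh=\omega g\,\varphi_h(\omega g)$ and
$\omega hg=\omega g\,\varphi_h(\omega)$. Thus for each $\omega\in\Omega$,
\begin{equation}\label{atpoint}
\delta_g(\omega h)=\delta_g(\omega)\iff\omega gh=\omega hg\iff
\varphi_h(\omega\delta_g(\omega))=\varphi_h(\omega).
\end{equation}
In particular, (iii) implies (i).

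Now assume (i) or (ii). Then the conditions in \eqref{atpoint} hold for at least
one $\omega$. For this $\omega$ and every $f\in H$, the element
$$\delta_g(\omega)\delta_g(\omega hf)=\delta_g(\omega h)\delta_g(\omega hf)$$
is a displacement of both $[g,hf]$ and $[g,f]$, by Lemma~\ref{basic}(iii).
By Lemmas~\ref{square} and~\ref{basic}(i), it lies in $h^\perp$. Hence all the
displacements of $g$ lie in a single coset $eh^\perp$. If (ii) holds, then
this coset is $h^\perp$. If (i) holds, then
$$\varphi_h(\omega'e)=\varphi_h(\omega'\delta_g(\omega'))=\varphi_h(\omega')$$
for all $\omega'\in\Omega$ by \eqref{atpoint}, so again $e\in h^\perp$.
Thus (iii) holds in both cases.
\end{proof}

\begin{corollary}\label{agree}
For each finite subset $\Phi$ of $\Omega$, there exist a nontrivial element of $G$
and a nontrivial element of $H$ that agree on $\Phi$.
\end{corollary}

\begin{proof}
Fix $\omega\in\Omega$ and write $\Phi=\{\omega h_1,\ldots,\omega h_r\}$ with
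$h_i\in H$. Put $K_0=H$ and $K_j=K_{j-1}\cap h_j^\perp$. We show by induction that
$K_j\ne1$. Let $1\ne e\in K_{j-1}$ and $g=\varphi_e(\omega)$. Then $e$ is a
displacement of $g$, so by Proposition~\ref{tfae} all displacements of $g$ lie in
$K_{j-1}$. If $[g,h_j]=1$, then $e\in K_j$ by the same proposition. Otherwise
$[g,h_j]$ has a nontrivial displacement, and this lies in $K_j$ by
Lemmas~\ref{basic}(iii) and~\ref{square}.

Now let $1\ne e\in K_r$. Then $h_i\in e^\perp$ for all $i$ by Lemma~\ref{basic}(i).
Hence the nontrivial element $\varphi_e(\omega)$ of $G$ agrees with $e$ on $\Phi$.
\end{proof}

\begin{corollary}\label{nakayama}
Let $a,b\in G$ and $h,f\in H$. Suppose that $a$ has a displacement in common with
$[b,h]$ and that $b$ has a displacement in common with $[a,f]$. Then $a=b=1$.
\end{corollary}

\begin{proof}
By Lemma~\ref{square}, one displacement of $a$ lies in $h^\perp$, and by
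Proposition~\ref{tfae} they all do. By Lemma~\ref{basic}(iii), so do all the
displacements of $[a,f]$. Hence $b$ has a displacement in $h^\perp$, and
Proposition~\ref{tfae} gives $[b,h]=1$. Thus $1$ is a displacement of $a$.
Since $G$ is regular, $a=1$. By symmetry, $b=1$.
\end{proof}

\smallskip
\section{Parallel projections}\label{sec3}

\noindent
From here on, $\mathcal A$ is an affine plane. The groups introduced in this
section are classical. In particular, Lemmas~\ref{groups}, \ref{transl}
and~\ref{boolean} are essentially the starting point of \cite{gleason}.
We include the short proofs.

\begin{notation}\label{pi}
Let $A$ and $B$ be distinct directions. For $k,l\in A$ and a direction $C\ne A$, let
$\pi_B(k,l;C)$ be the permutation of the set $B$ that maps $B_p$ to $B_q$ whenever
$p\in k$ and $q\in l$ lie on a line in $C$. Thus
$\pi_B(k,k;C)=\pi_B(k,l;B)=1$ and
\begin{equation}\label{chain}
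\pi_B(k,l;C)\,\pi_B(l,n;C)=\pi_B(k,n;C)
\end{equation}
for all $k,l,n\in A$. For $k\ne l$ and for $C\notin\{A,B\}$, respectively, we put
$$R_B(k,l)=\{\pi_B(k,l;D);\ D\ne A\},\qquad
S_B(A,C)=\{\pi_B(k,l;C);\ k,l\in A\}.$$
\end{notation}

\begin{remark}\label{base}
Let $k_0,\ldots,k_r\in A$ with $k_r=k_0$, and identify $B$ with the line $k_0$ via
$B_p\mapsto p$. Then the product
$$\pi_B(k_0,k_1;C_1)\cdots\pi_B(k_{r-1},k_r;C_r)$$
becomes the composite of the parallel projections $k_{i-1}\to k_i$ along $C_i$.
As a permutation of $k_0$, it is therefore independent of $B$. For example,
$\pi_B(k,l;C)\pi_B(k,l;D)^{-1}$ and $\pi_D(k,l;C)$ give the same permutation of~$k$.
\end{remark}

\begin{remark}\label{commute}
Put $a=\pi_B(k,l;C)$, $b=\pi_B(k,l;D)$ and $c=\pi_B(k,n;C)$. In
Definition~\ref{defPT}, the lines $k,l,k,\ldots$ with the directions
$C,B,D,C,B,D$ yield the product $aba^{-1}b^{-1}$. The lines $k,l,n,k,\ldots$ with
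the directions $C,B,C,B,C,B$ yield $ac^{-1}a^{-1}c$. Hence the little Pappus
condition says that $a$ and $b$ always commute, and the Thomsen condition says that
$a$ and $c$ always commute. We call $\mathcal A$ {\it commutative} if it satisfies
both conditions.
\end{remark}

\begin{lemma}\label{groups}
Suppose that $\mathcal A$ is commutative. Then each of the sets $R_B(k,l)$ and
$S_B(A,C)$ is an abelian group acting regularly on $B$. For any fixed $k\in A$,
every element of $S_B(A,C)$ has the form $\pi_B(k,l;C)$ with $l\in A$.
\end{lemma}

\begin{proof}
Let $\beta,\gamma\in B$ and $p=\beta\cap k$. Then $\pi_B(k,l;C)$ maps $\beta$ to
$\gamma$ precisely when $C_p$, $l$ and $\gamma$ have a common point. This can be
achieved by choosing $C$ when $l\ne k$ is given, and by choosing $l$ when
$C\ne B$ is given. In either case we have a transitive set of commuting
permutations. The group it generates is transitive and abelian, hence regular, and
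so coincides with this set. By \eqref{chain}, the second set is all of $S_B(A,C)$.
\end{proof}

\begin{lemma}\label{transl}
Suppose that $\mathcal A$ is commutative and that $s\in S_B(A,C)$ commutes with
$\pi_B(k,l;D)$ for all $k,l\in A$ and all $D\ne A$. Then the map
$p\mapsto A_p\cap B_ps$ is a translation.
\end{lemma}

\begin{proof}
The map is bijective and preserves each line in $A$. Two points $p\in k$ and $q\in l$
lie on a line in $D$ if and only if $\pi_B(k,l;D)$ maps $B_p$ to $B_q$. By
hypothesis, this holds if and only if it maps $B_ps$ to $B_qs$. Thus we have a
collineation fixing every direction. By Lemma~\ref{groups}, it has a fixed point
only if $s=1$.
\end{proof}

The next identity is of the kind familiar from Sidki's weak commutativity
\cite{sidki}.

\begin{lemma}\label{exchange}
Suppose that $\mathcal A$ is commutative, let $k,l,n\in A$ and put
$$a=\pi_B(k,l;C),\quad b=\pi_B(k,l;D),\quad c=\pi_B(k,n;C),\quad d=\pi_B(k,n;D).$$
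Then $[a,d]=[b,c]$. This element commutes with $a$ and $d$, and its square is~$1$.
\end{lemma}

\begin{proof}
By Remark~\ref{commute}, the groups $\langle a,d\rangle$ and $\langle b,c\rangle$
centralize each other, and $a^{-1}c=\pi_B(l,n;C)$ commutes with
$b^{-1}d=\pi_B(l,n;D)$. Therefore
$$[a^{-1},d]\,[c,b^{-1}]=1.$$
These two commutators thus lie in both groups and are central in both. Hence both
groups are nilpotent of class at most~$2$, and the equation becomes $[a,d]=[b,c]$.
By Remark~\ref{base}, the elements $ab^{-1}$ and $cd^{-1}$ correspond to
$\pi_D(k,l;C)$ and $\pi_D(k,n;C)$, so they commute too. This gives
$[a,d^{-1}][b^{-1},c]=1$, that is, $[a,d]^2=1$.
\end{proof}

\begin{remark}\label{triangle}
Call a triangle $p,q,r$ {\it Boolean} if the three lines through its vertices
parallel to the opposite sides are concurrent. Thus $\mathcal A$ is Boolean if and
only if all its triangles are. Let $k=pq$, let $l$ be the parallel to $k$
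through $r$, and let $B$ and $C$ be the directions of $qr$ and $pr$.
Then $\pi_B(k,l;C)$ maps $B_p$ to $B_q$, and it maps $B_q$ to the line in $B$
through $C_q\cap l$. Hence the triangle is Boolean if and only if
$\pi_B(k,l;C)$ interchanges $B_p$ and $B_q$.
\end{remark}

\begin{lemma}\label{boolean}
The plane $\mathcal A$ is Boolean if and only if $\pi_B(k,l;C)^2=1$ for all
$B,k,l,C$ as in Notation~{\rm\ref{pi}}. In this case $\mathcal A$ is commutative.
\end{lemma}

\begin{proof}
The first assertion follows from Remark~\ref{triangle}, because any $k\ne l$,
$C\ne B$ and $p\in k$ arise there from the triangle with $r=C_p\cap l$ and
$q=B_r\cap k$. Now let $\mathcal A$ be Boolean and let $a,b,c$ be as in
Remark~\ref{commute}. Then $a$, $b$ and $c$ have square~$1$. So do $a^{-1}c$, by
\eqref{chain}, and $ab^{-1}$, by Remark~\ref{base}. Hence $a$ commutes with $b$
and~$c$.
\end{proof}

\begin{proposition}\label{pairs}
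Suppose that $\mathcal A$ is Boolean, and fix distinct directions $A$ and~$B$.
Then any two of the groups $R_B(k,l)$, where $k,l\in A$, and $S_B(A,C)$ satisfy
Hypothesis~{\rm\ref{hyp}} with $\Omega=B$.
\end{proposition}

\begin{proof}
These groups are regular elementary abelian $2$-groups by Lemmas~\ref{groups}
and~\ref{boolean}. Each of their elements lies in some $S_B(A,C)$, so it suffices
to consider $x\in S_B(A,C)$ and $y\in S_B(A,D)$. By Lemmas~\ref{groups}
and~\ref{exchange}, $(xy)^4=[x,y]^2=1$.

Suppose that $B_px=B_py=\beta$ for some point $p$. To show that $xy=yx$, we may
assume that $\beta\ne B_p$ and $C\ne D$. Put $q=C_p\cap\beta$ and
$r=D_p\cap\beta$. The triangle $p,q,r$ is Boolean, so $B_p$, $D_q$ and $C_r$ have
a common point $s$. By regularity,
$$x=\pi_B(A_p,A_q;C)=\pi_B(A_s,A_r;C),\qquad
y=\pi_B(A_q,A_s;D)=\pi_B(A_r,A_p;D),$$
since all these elements interchange $B_p$ and $\beta$. By Remark~\ref{base}, the
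product $xyxy$ gives the same permutation of $A_p$ as
$$\pi_D(A_p,A_q;C)\,\pi_D(A_s,A_r;C)\in S_D(A,C).$$
This permutation fixes $p$, which is projected in turn to $q$, $s$, $r$ and~$p$.
Since $S_D(A,C)$ is regular, it follows that $xyxy=1$.
\end{proof}

\smallskip
\section{Boolean planes}\label{sec4}

\noindent
This section is devoted to the result below, from which Theorem~\ref{thm1}
follows at once. Its proof applies Corollary~\ref{agree} to projections between the
lines of one direction and Corollary~\ref{nakayama} to projections between the lines
of another.

\begin{theorem}\label{key}
Suppose that $\mathcal A$ is Boolean. Let $A$ and $B$ be distinct directions, and
let $Y$ and $\tilde Y$ be directions different from both. Then
$S_A(B,Y)=S_A(B,\tilde Y)$.
\end{theorem}

\begin{proof}
We use Lemmas~\ref{groups} and~\ref{boolean} without further mention.
Let $o,u,v$ be three distinct points on a line $\ell\in B$. Let $s$ be the
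element of $S_A(B,Y)$ that interchanges $A_o$ and $A_v$, and define $w\in\ell$ by
$A_w=A_us$. Since $S_A(B,Y)$ is abelian, $w$ does not change when $u$ and $v$ are
swapped. Define $\tilde w$ in the same way using $\tilde Y$. Every line in $A$
meets $\ell$, so it suffices to show that $w=\tilde w$.

Put
$$p=A_o\cap Y_v,\quad q=A_o\cap Y_u,\quad
\tilde p=A_o\cap\tilde Y_v,\quad\tilde q=A_o\cap\tilde Y_u.$$
By Proposition~\ref{pairs}, we can apply Corollary~\ref{agree} to the groups
$R_B(A_o,A_u)$ and $R_B(A_o,A_v)$. We obtain nontrivial elements
$$g=\pi_B(A_o,A_u;D)\quad\text{and}\quad h=\pi_B(A_o,A_v;E)$$
that agree on $\ell$, $B_p$, $B_q$, $B_{\tilde p}$ and $B_{\tilde q}$.
Note that $D,E\notin\{A,B\}$. Let $m=\ell g=\ell h$, so $m\ne\ell$.
For each point $x\in\ell$, put $x'=A_x\cap m$. Then $u'\in D_o$ and $v'\in E_o$.

\medskip\noindent
{\bf Step 1.} {\it The lines $D_v$ and $E_u$ meet $m$ in the same point $z$.
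If $Y\in\{D,E\}$, then $z=w'$.}

\begin{proof}
The commuting elements $\pi_A(\ell,m;D)$ and $\pi_A(\ell,m;E)$ map $A_o$ to $A_u$
and to $A_v$, respectively. Hence the image of $A_v$ under the first equals the
image of $A_u$ under the second. This is the first claim, and the common image
is $A_z$. If $Y=E$, then $\pi_A(\ell,m;E)=s$, so $A_z=A_w$. The case $Y=D$ is
symmetric.
\end{proof}

We will show that $z=w'$ in all cases. The same argument, with the same $g$, $h$,
$m$ and $z$, then gives $z=\tilde w'$, and hence $w=\tilde w$.

Assume, therefore, that $z\ne w'$. Then $Y\notin\{D,E\}$ by Step~1, and the lines
$k=Y_{w'}$ and $n=Y_z$ are distinct. Thus
$$a=\pi_B(k,n;D)\quad\text{and}\quad b=\pi_B(k,n;E)$$
are nontrivial elements of $R_B(k,n)$. Let
$$c=\pi_B(k,n;C)\in R_B(k,n),\qquad d\in S_B(Y,D),\qquad e\in S_B(Y,E)$$
be the elements of these three groups that interchange $\ell$ and $m$.
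Note that $C\notin\{Y,B\}$.

\medskip\noindent
{\bf Step 2.} {\it We have $B_p\,da=B_p\,e$ and $B_q\,eb=B_q\,d$.}

\begin{proof}
Put $p_1=A_o\cap Y_{v'}$. The element $t=\pi_B(A_o,A_v;Y)$ interchanges $B_p$ with
$\ell$ and $B_{p_1}$ with $m$. It commutes with $h$, so
$B_ph=\ell th=\ell ht=B_{p_1}$. By the choice of $g$ and $h$, therefore,
\begin{equation}\label{gh}
B_pg=B_ph=B_{p_1}.
\end{equation}

Let $r=A_u\cap B_{p_1}$. Since $B_pg=B_{p_1}$, we have $r\in D_p$.
The element $\pi_A(m,B_{p_1};Y)$ maps $A_v=A_{v'}$ to $A_o=A_{p_1}$, so it
equals $s$. It therefore maps $A_w=A_{w'}$ to $A_u$, which means that
$r\in Y_{w'}=k$. Since $p\in Y_v$, it follows that $\pi_B(Y_v,k;D)$ maps $B_p$ to
$B_r=B_{p_1}$. Next, $z\in D_v$, so $\pi_B(Y_v,n;D)$ maps $\ell$ to $m$ and hence
equals $d$. By \eqref{chain}, $da=\pi_B(Y_v,k;D)$. Thus
$$B_p\,da=B_{p_1}.$$

Now let $x=A_v\cap B_p$. Since $\ell t=B_p$, we have $x\in Y_o$. By \eqref{gh},
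$B_{p_1}h=B_p$, so $x\in E_{p_1}$. Hence $\pi_B(Y_o,Y_{v'};E)$ maps $B_p=B_x$ to
$B_{p_1}$. Since $v'\in E_o$, this element also maps $\ell$ to $m$, so it
equals~$e$. Thus
$$B_p\,e=B_{p_1},$$
and the first equation is proved.

Swapping $u$ and $v$ interchanges $p$ with $q$, $g$ with $h$, $D$ with $E$,
$a$ with $b$ and $d$ with $e$. It leaves $w$, $m$, $z$, $k$ and $n$ unchanged.
This gives the second equation.
\end{proof}

\noindent
{\bf Step 3.} {\it For each $\beta\in B$, there exist $f_1,f_2\in S_B(Y,C)$ such
that}
$$\beta d\,[a,f_1]=\beta c=\beta e\,[b,f_2].$$

\begin{proof}
Choose $l\in Y$ such that $y=\pi_B(k,l;D)$ maps $\ell$ to $\beta$, and put
$f_1=\pi_B(k,l;C)$. By Lemma~\ref{exchange}, $[y,c]=[f_1,a]=[a,f_1]$. Since
$\ell c=\ell d$ and $d$ commutes with $y$, we have
$$\beta c=\ell yc=\ell cy\,[y,c]=\ell dy\,[a,f_1]=\beta d\,[a,f_1].$$
The same argument with $E$ in place of $D$ yields $f_2$.
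\end{proof}

By Proposition~\ref{pairs}, the groups $G=R_B(k,n)$ and $H=S_B(Y,C)$ satisfy
Hypothesis~\ref{hyp}. In the last step, displacements refer to this pair.

\medskip\noindent
{\bf Step 4.} {\it We have $a=b=1$.}

\begin{proof}
Apply Step~3 with $\beta=B_p$ and put $\gamma=\beta e$. By Step~2,
$\beta d=\gamma a$. Hence
$$\gamma\,a^{f_1}=\gamma a\,[a,f_1]=\gamma\,[b,f_2].$$
By Lemma~\ref{basic}(ii), it follows that $a$ has a displacement in common with
$[b,f_2]$. Next apply Step~3 with $\beta=B_q$, call the resulting elements $f_3$
and $f_4$, and put $\gamma=\beta d$. This time Step~2 gives $\beta e=\gamma b$, so
$$\gamma\,b^{f_4}=\gamma b\,[b,f_4]=\gamma\,[a,f_3].$$
Thus $b$ has a displacement in common with $[a,f_3]$. The claim now follows from
Corollary~\ref{nakayama}.
\end{proof}

Step~4 contradicts the fact that $a$ and $b$ are nontrivial. Hence $z=w'$, and
Theorem~\ref{key} is proved.
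\end{proof}

\smallskip
\section{The proofs of Theorems~\ref{thm1}, \ref{thm2} and~\ref{thm3}}\label{sec5}

\begin{proof}[Proof of Theorem~{\rm\ref{thm1}}]
Suppose that $\mathcal A$ is Boolean. Let $p$ and $q$ be distinct points, let $B$ be
the direction of $pq$, and choose two further directions $A$ and $Y$. Let
$s\in S_A(B,Y)$ map $A_p$ to $A_q$. By Theorem~\ref{key}, the abelian group
$S_A(B,Y)$ contains $\pi_A(k,l;D)$ for all $k,l\in B$ and all $D\ne B$.
By Lemma~\ref{transl}, with the roles of $A$ and $B$ exchanged, $s$ yields a
translation of order~$2$ that maps $p$ to $q$. Hence $\mathcal A$ is a translation
plane and every nontrivial translation has order~$2$.

Conversely, let $\tau$ be a translation of order~$2$ of any affine plane. If
$p,p\tau,r$ is a triangle, then $p,p\tau,r\tau,r$ is a parallelogram whose diagonals
are interchanged by $\tau$ and are thus parallel. Therefore
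\begin{equation}\label{invol}
\text{every triangle of the form $p,\,p\tau,\,r$ is Boolean.}
\end{equation}
If the translation group is transitive and of exponent~$2$, then every triangle has
this form.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm2}}]
The line through two diagonal points of a quadrangle contains none of its vertices.
When this line is removed, the quadrangle becomes a parallelogram. Hence
$\mathcal P$ is a Fano plane if and only if all its affine parts are Boolean.
By Theorem~\ref{thm1}, this holds if and only if they are all translation planes
with translation groups of exponent~$2$.

We now use two classical results. First, the projective planes all of whose affine
parts are translation planes, that is, the Moufang planes, are exactly the planes
over alternative division rings $F$. Each of their translation groups is isomorphic
to the additive group $F\times F$; see \cite[Chapter~VI]{HP} or \cite{pickert}.
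Second, an alternative division ring is either associative or an octonion division
algebra \cite{bruck,kleinfeld}. The group $F\times F$ has exponent~$2$ precisely
when $\mathrm{char}(F)=2$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm3}}]
In a translation plane, $\pi_B(k,l;C)$ is induced on $B$ by the translation along
$C$ that maps $k$ to $l$. These permutations commute, so the plane is commutative by
Remark~\ref{commute}.

Suppose, conversely, that $\mathcal A$ is commutative. By Theorem~\ref{thm1}, we may
assume that it is not Boolean. By Remark~\ref{base} and Lemma~\ref{groups}, the
group $R_B(k,l)$, viewed as a regular permutation group of the line $k$, does not
depend on $B$. We denote it by $R(k,l)$.

We claim that no translation has order~$2$. By Remark~\ref{triangle}, a triangle
$p,q,r$ is Boolean if and only if the element of $R(k,l)$ that maps $p$ to $q$ is an
involution, where $k=pq$ and $l$ is the parallel to $k$ through $r$. Hence being
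Boolean is unaffected when one vertex is moved parallel to the opposite side.
Suppose that $\tau$ is a translation of order~$2$, let $p,q,r$ be any triangle and
put $q^*=p\tau$. After moving $q$ if necessary, we have $q^*\notin pq$. We can then
move $r$ until $pr$ is parallel to $qq^*$, and finally move $q$ to $q^*$.
By \eqref{invol}, the original triangle is Boolean. This contradicts our assumption
on $\mathcal A$ and proves the claim.

Let $a=\pi_B(k,l;C)$, where $k,l\in A$. By Lemmas~\ref{groups} and~\ref{exchange},
$[a^2,d]=[a,d]^2=1$ for all $d$ in all the groups $S_B(A,D)$. By
Lemma~\ref{transl}, therefore, $a^2$ yields a translation $\tau_a$. By
Lemma~\ref{boolean}, we can choose $a$ such that $\tau_a\ne1$, and then
$\tau_a^2\ne1$ by the claim. We now view this $a$ as an element of $R(k,l)$ and fix
$o\in k$. Then $q=oa^4$ is different from $o$.

Let $r$ be an arbitrary point not on $k$. From now on, $B$ and $C$ denote the
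directions of $or$ and $qr$. Put $S=S_B(A,C)$, regard $a$ as an element of
$R_B(k,l)$, and choose $d\in S$ with $B_od=B_oa$. By Lemma~\ref{exchange},
$a^4d^{-4}=(ad^{-1})^4$. This element fixes $B_o$, so $B_od^4=B_q$.
Assign to each point $p$ the coordinates $(x,y)\in S\times S$ given by
$$x=\pi_B(k,A_p;C)\quad\text{and}\quad B_oy=B_p.$$
The lines in $A$, $B$ and $C$ are then the sets on which $x$, $y$ and $x^{-1}y$,
respectively, are constant. Thus $o=(1,1)$, $q=(1,d^4)$ and $r=(d^{-4},1)$.
The permutation $a'=\pi_A(B_o,B_od^{-1};C)$ acts on $A$ by $x\mapsto xd^{-1}$.
Hence the translation $\tau_{a'}^2$ maps $o$ to~$r$.

The orbit of $o$ under the translation group thus contains every point not on~$k$.
A translation that moves $o$ off $k$ moves every point of $k$ off $k$, so this orbit
contains $k$ as well. Therefore $\mathcal A$ is a translation plane.
\end{proof}

\bigskip
\end{document}
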